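\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\PlGH}[1]{\operatorname{Pl\text{-}GH}(#1)}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\gt}{\mathbin{\hat\otimes}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\FP}{\mathsf{FP}}
\newcommand{\shP}{\#\mathrm P}

\title{A Dichotomy for Planar Graph Homomorphisms\\
with Complex Weights and Nonbipartite Support}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the planar partition function of a symmetric complex
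algebraic matrix of any finite order is either polynomial-time computable
or $\shP$-hard, provided its support has no bipartite component with an
edge. This covers every symmetric spin system with complex Boltzmann
weights and no hard constraints. The proof removes planarity from the
problem. Unless evaluation is hard, the interaction splits into Ising
factors and a complex Hadamard matrix. A four-cycle of Hadamard edges
then satisfies the braid relation. A finite reference frame and one
auxiliary loop in each face turn this braiding into a symmetry. The
result is an equivalent Holant problem on unrestricted graphs, with
fermionic signs, for which we prove the required dichotomy.
\end{abstract}

\section{Introduction}

A spin system gives a weight to every coloring of a graph, and its
partition function adds up these weights. With nonnegative weights, the
sum counts objects or normalizes a distribution. With complex weights it
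is an amplitude, as in quantum circuits, link invariants, and the study
of partition function zeros. Its terms can then cancel, and cancellation
is a source of algorithms, such as the evaluation of Gauss sums.

Planarity is another source, through the Fisher--Kasteleyn--Temperley
(FKT) algorithm. Liu and Meng \cite{LM} showed that for nonnegative
weights it contributes exactly the tensor products of zero-field Ising
models. What happens when planarity and cancellation act together? Is
there still a dichotomy, as there is on general graphs \cite{CCL}?

For a symmetric $q\times q$ matrix $M$ and vertex weights $w$, put
\[
 Z_{M,w}(G)=\sum_{\xi:V(G)\to[q]}\ \prod_{v\in V(G)}w_{\xi(v)}
                 \prod_{uv\in E(G)}M_{\xi(u),\xi(v)}.
\]
The problem $\PlGH{M,w}$ asks for this value on planar multigraphs, and
we omit $w$ when all weights are one. The \emph{support} of $M$ is the
graph on $[q]$, possibly with loops, formed by its nonzero entries.

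\subsection{Main results}

\begin{theorem}[Complex interactions]\label{thm:main}
Let $M$ be a symmetric matrix with complex algebraic entries, and let $w$
be positive and algebraic. Suppose that every support component with an
edge contains a loop or an odd cycle. Then $\PlGH{M,w}$ is in $\FP$ or is
$\shP$-hard under polynomial-time Turing reductions.
\end{theorem}

The hypothesis holds whenever $M$ has no zero on its diagonal, and so for
all algebraic Boltzmann weights $e^{-\beta E_{ij}}$ with complex
parameters. The order, rank, and symmetries of $M$ are unrestricted.

The reason for the dichotomy is that planarity can be traded for signs. A
\emph{super space} is a Hilbert space split into an even and an odd part.
Its crossing is the graded swap
$a\otimes b\mapsto(-1)^{|a||b|}b\otimes a$. The \emph{fermionic Holant
problem} of a set of even tensors asks for their contraction along an
arbitrary graph, drawn in the plane with a graded swap at each crossing.

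\begin{theorem}[Removing planarity]\label{thm:structure}
Let $M,w$ be as above, with connected nonbipartite support. Either
$\PlGH{M,w}$ is $\shP$-hard, or both of the following hold.
\begin{enumerate}
\item There are a symmetric complex Hadamard matrix $H$ whose entries are
roots of unity, maps $c$ and $s_r:[q]\to\{\pm1\}$, and nonzero numbers
$a_i,z_r$ such that
\[
 M_{ij}=a_ia_j\,H(c(i),c(j))\prod_{r=1}^d z_r^{[s_r(i)\ne s_r(j)]}.
\]
\item $\PlGH{M,w}$ is Turing equivalent to the fermionic Holant problem
of a finite set of algebraic tensors closed under adjoints.
\end{enumerate}
\end{theorem}

Two questions are not settled here. We do not treat bipartite support
components, and we do not give a procedure that decides on which side of
the dichotomy a given matrix lies.

\subsection{Related work}

On general graphs, dichotomies are known for zero--one \cite{DG},
nonnegative \cite{BG}, real \cite{GGJT}, and complex \cite{CCL} symmetric
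matrices, and for complex counting CSP \cite{CC}. Zhou \cite{Zhou}
recently classified complex Holant problems on every finite domain; see
also \cite{RE}.

On planar graphs, complex weights are understood on the Boolean domain
\cite{GW,CF}, and real weights on three states \cite{CM}. For arbitrary
domains, Cai, Maran and Young \cite{CMY} classified the nonnegative
matrices whose colors can be separated by gadgets. The nonnegative case
was completed by Liu and Meng \cite{LM} and independently by Cai and Tang
\cite{CT}. That theorem is our only planar hardness input.

Signs bring new phenomena. All Hadamard graphs of a given order have the
same planar homomorphism counts \cite{ChanMartin,Gromada,MR}, so planar
values need not reveal the algebraic structure that governs general
graphs. For planar problems with constraints of unbounded arity,
tractability is undecidable unless $\FP=\shP$ \cite{Whistler}. We
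therefore do not classify the Hadamard matrices that occur. We replace
each by a different model with the same values.

Several ideas are borrowed. The four-cycle of a Hadamard matrix is the
classical biunitary of a spin model \cite{Jones}. Our marker is a finite,
exact version of a quantum reference frame \cite{BRS}. Detecting
transparent objects with an encircling loop is standard for braided
categories \cite{Muger03}, and the new model comes from
Doplicher--Roberts reconstruction \cite{DR,Muger07}. Fermionic Holant
problems are an ordered form of mixed partition functions \cite{RS}.
Section~\ref{sec:fermion} follows the division into classical labels,
matrix factors, and Pauli factors used in \cite{Zhou,RE}, and adds
Majorana factors to it. Its summation over labels is the method of Cai
and Chen \cite{CC}.

\subsection{Proof overview}

We assume throughout that the problem is not hard. By the nonnegative
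theorem, every positive matrix that we can simulate is of Ising type.
Section~\ref{sec:split} shows that its Ising coordinates split off as a
tensor factor of the whole system. What remains is a Hadamard matrix from
which only constant positive symmetric matrices can be simulated.

This restriction on binary gadgets controls gadgets of every arity. If a
simulated subspace of $A\otimes R$ contains $A\otimes v$ for one nonzero
$v$, then it has the form $A\otimes R'$. Section~\ref{sec:cross} uses
this fact three times. It gives the braid relation for the four-cycle. It
bounds the effect of dragging wires across a tensor, so that one marker
of bounded dimension can absorb all such effects. Finally, it lets loops
in the faces cancel the difference between overcrossings and
undercrossings.

Section~\ref{sec:fermion} treats the resulting fermionic problem. Once
classical labels are fixed, a network factors into traces, a Gauss sum,
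and a Pfaffian.

\section{Planar simulation tools}\label{sec:tools}

A \emph{wire} carries a finite-dimensional Hilbert space. A \emph{box} is
an algebraic tensor with cyclically ordered legs. We read it as a vector,
or as a linear map by cutting its legs into two intervals. Its adjoint is
its conjugate mirror image. A \emph{gadget} is a planar contraction of
boxes, and a \emph{cup} is a bent wire. The \emph{marginal} of $F$ on a
leg is the contraction of $F$ with $F^*$ along all other legs. A box is
\emph{tight} if all its marginals are positive definite. We write $\circ$
for entrywise products and powers.

A \emph{language} is a set of boxes closed under adjoints. It is
\emph{hard} if evaluating closed planar networks over some finite subset
is $\shP$-hard.

\subsection{Interpolation}

Suppose that gadgets $F_j$, constructible in time polynomial in $j$,
satisfy $F_j=\sum_{\lambda\in\Lambda}\lambda^jC_\lambda$, where $\Lambda$
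is a finite set of nonzero algebraic numbers. Substituting $F_j$ at $k$
places of a network gives an exponential sum in $j$ with polynomially
many bases. Vandermonde inversion recovers its coefficients, as in
\cite[Lemma~2.1]{LM}. We can therefore simulate
$\sum_\lambda\chi(\lambda)C_\lambda$ for every homomorphism
$\chi:\langle\Lambda\rangle\to\overline{\mathbb Q}^\times$. If $\Lambda$
is positive, we can also simulate $C_{\max\Lambda}$.

A box is \emph{available} if it arises from the language by finitely many
gadgets, algebraic scalars, adjoints, and such interpolations. Every
finite set of available boxes reduces to the language. Parallel copies of
a matrix give its entrywise images under $\chi$, with zeros kept. These
include its conjugate, modulus, and support. For a nonnegative matrix
they also give the indicator of its largest entries. Serial copies of a
positive semidefinite operator give its rational powers on its support,
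and the projections onto its support and its top eigenspace. Hence
pseudoinverses are available. We use the range of an available orthogonal
projection as a new wire.

\subsection{Hardness endpoints and the FKT algorithm}

A \emph{bit system} on a finite set $Y$ is a map $s:Y\to\{\pm1\}^d$ whose
fibers have equal size. An \emph{Ising matrix} in $s$ has entries
$\prod_r\rho_r^{[s_r(x)\ne s_r(y)]}$. It is \emph{proper} if
$0<\rho_r<1$ for all $r$. Put
$W(z)=\left(\begin{smallmatrix}1&z\\z&1\end{smallmatrix}\right)$.

\begin{theorem}[Liu and Meng \cite{LM}]\label{thm:LM}
Let $N$ be symmetric and nonnegative, and let $u$ be positive, both
algebraic.
\begin{enumerate}
\item Unless $\PlGH{N,u}$ is hard, each support component is a zero
singleton, complete bipartite, or complete with all loops.
\item Unless $\PlGH N$ is hard, on each component of the last kind we
have $N(x,y)=a(x)a(y)E(x,y)$, where $a>0$ and $E$ is a positive Ising
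matrix in some bit system.
\item If $N$ is a proper Ising matrix in $s$ on some component, then
$\PlGH{N,u}$ is hard unless $u$ has the same sum on every fiber of $s$.
\end{enumerate}
\end{theorem}

We apply part 1 to a nonsymmetric matrix through its bipartite double. In
part 3, $u$ may vanish outside the component, since colors of weight zero
can be deleted.

A nonnegative matrix has \emph{block rank one} if each component of its
bipartite support has rank one.

\begin{theorem}[Unrestricted graphs]\label{thm:ends}\leavevmode
\begin{enumerate}
\item A counting CSP is $\shP$-hard if its gadgets realize a nonnegative
matrix, indexed by tuples, that is not of block rank one \cite{BG,CC}.
\item Let $P$ be a real algebraic positive definite operator on
$\mathbb R^k\otimes\mathbb R^k$ that is not a tensor product. The Holant
problem with the four-leg signature $P$ is $\shP$-hard
\cite[Theorem~3.1]{Zhou}.
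\end{enumerate}
\end{theorem}

The FKT algorithm evaluates planar networks of complex matrices $W(z)$.
It also allows factors $s_v\in\{\pm1\}$ at selected vertices. An odd
number of them in a component gives zero. An even number can be paired by
paths, along which $z$ is replaced by $-z$.

\subsection{Spin systems}

A \emph{spin system} consists of a finite set $X$, a matrix $C$, and a
set of unary functions on $X$, all over one number field. The matrix is
symmetric and nowhere zero, has unit diagonal, and has no two
proportional rows. Each unary is declared even or odd.

There are two kinds of wire, an even wire $A$ and an odd wire $V$, both
carrying $\mathbb C^X$. The language contains $C$ with two $V$-legs, each
unary with one leg of its parity, and their adjoints. It also contains
the \emph{spiders}: equality tensors with any number of $A$-legs and an
even number of $V$-legs. The set of unaries may be infinite, in which
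case an instance lists the values of those it uses.

\begin{lemma}\label{lem:system}
Let $M$ have connected nonbipartite support, and suppose $\PlGH{M,w}$ is
not hard. Then it reduces to a spin system, every finite part of which
reduces back to it.
\end{lemma}
\begin{proof}
Theorem~\ref{thm:LM}, applied to $|M|$, shows that $M$ is nowhere zero.
Choose $a_i$ with $a_i^2=M_{ii}$ and put $C_{ij}=M_{ij}/(a_ia_j)$.
Proportional rows of $C$ have ratio $\pm1$, and we choose the signs of
the $a_i$ to make them equal. Let $X$ be the set of row classes. Put
$f_k(x)=\sum_{i\in x}w_ia_i^k$, with the parity of $k$. Then $Z_{M,w}(G)$
is the network with $C$ on the edges and $f_{\deg v}$ at each vertex $v$.

Conversely, $M$ supplies $\overline M$, and loops supply the unaries
$a_i^{\pm2}$, $\bar a_i^{\pm2}$, and $|a_i|^{\pm2}$. So we can simulate
graphs with edges $C,\overline C$ in which each vertex carries any one
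$f_k$ or $\bar f_k$ of the parity of its degree. It remains to remove the
background weight $D=\diag(f_0)$, which we do as in
\cite[Lemma~2.4]{LM}. For large odd $p$, the matrix
$G=(CDC^*)^{\circ p}$ is positive definite. Interpolating the chains
$G(DG)^{j-1}$ to $j=0$ gives the edge $D^{-1}$. Its loop cancels $f_0$.
Equality edges then attach any number of unaries to a vertex.
\end{proof}

\section{Splitting off the Ising factors}\label{sec:split}

Fix a spin system that is not hard. Nonnegative matrices in this section
have $A$-legs.

\subsection{Common coordinates and phases}

For $Y\subseteq X$, let $\mathcal P_Y$ consist of the positive blocks
$N[Y]$, where $N$ is available, symmetric, and nonnegative, and $Y$ is a
support component of $N$. Call a matrix on $Y$ \emph{multiplicative} in
$s$ if it equals $c\prod_r\ell_r^{[s_r(x)\ne s_r(y)]}$ with $c>0$ and
$\ell_r\ge0$.

\begin{lemma}[Common bits]\label{lem:bits}\leavevmode
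\begin{enumerate}
\item If $\mathcal P_Y\ne\varnothing$, there is one bit system in which
all members are Ising matrices up to diagonal rescaling, and in which
some member is proper.
\item Let $E\in\mathcal P_Y$ be proper in a bit system $s$. Let $N$ be
available, symmetric, and nonnegative, with no entries between $Y$ and
its complement. If $N[Y]$ depends only on $s$ and has positive diagonal,
then it is multiplicative in $s$.
\end{enumerate}
\end{lemma}
\begin{proof}
Loops let us normalize members to have unit diagonal. Their entrywise
logarithms form an additive semigroup. By Theorem~\ref{thm:LM}, it is
covered by finitely many linear spaces, one for each bit system. Taking
generic sums shows that it lies in one of them. Discard the unused bits.
A generic sum uses all remaining bits, and the normalized matrix square
of that member is proper.

For part 2, consider the doubly centered logarithm of $E$. Its column
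space is spanned by the $s_r$, and also by some of the common bits. A
$\pm1$-valued linear combination of independent bits is one of them, up
to sign. So the $s_r$ are among the common bits. The matrix $E\,N[Y]\,E$
belongs to $\mathcal P_Y$ and depends only on $s$. Its diagonal is an
available unary, and is constant by Theorem~\ref{thm:LM}(3). Thus it is a
multiple of an Ising matrix in $s$. Cancel the invertible factors
$W(\rho_r)$ on both sides.
\end{proof}

Write $[x,y]$ for the set of $z\in Y$ such that $s(z)$ lies on a shortest
path from $s(x)$ to $s(y)$ in the cube.

\begin{lemma}[Phases along geodesics]\label{lem:phase}
Let $N$ be available, and suppose that $|N|$ equals a proper Ising matrix
$E$ on a support component $Y$. Assume that $N$ is positive semidefinite,
or that $N$ is symmetric and $s$ is injective. Then $\phi=N/|N|$
satisfies $\phi(x,z)\phi(z,y)=\phi(x,y)$ for all $z\in[x,y]$.
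\end{lemma}
\begin{proof}
In the semidefinite case, rows in one fiber are parallel. In both cases,
the claim therefore holds when $z$ shares a fiber with $x$ or $y$, and
the moduli below depend only on $s$. As $h\to\infty$,
\[
 \bigl|(\phi\circ E^{\circ h})^2\bigr|(x,y)
   =E(x,y)^h\bigl(L(x,y)+o(1)\bigr),\qquad
 L(x,y)=\Bigl|\sum_{z\in[x,y]}\phi(x,z)\phi(z,y)\Bigr|.
\]
By Lemma~\ref{lem:bits}, $L$ is multiplicative. If fibers have size
$\mu$, then $L=\mu$ at distance zero and $L=2\mu$ at distance one. Hence
$L=2^k\mu$ at distance $k$. This is the number of terms in the sum, so
all terms are equal.
\end{proof}

\subsection{The product decomposition}

Let $s:X\to\{\pm1\}^d$ be the common bit system of $\mathcal P_X$, with
fibers $X_t$. Let $E$ be a proper member, and let $\delta$ be the
indicator of its largest entries, so that $\delta(x,y)=[s(x)=s(y)]$.

Write the group generated by the entries of $C^{\circ2}$ as a finite
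group times a free group on generators $\gamma_j$. Let $e_j(x,y)$ be the
exponent of $\gamma_j$ in $C(x,y)^2$. Each matrix $2^{e_j}$ belongs to
$\mathcal P_X$. Hence $T=\prod_j\sqrt{\gamma_j}^{\,e_j}$ is an available
complex Ising matrix in $s$. We obtain
\[
 C=K\circ T,
\]
where $K$ is available and its entries are roots of unity. Distinct rows
of $K$ in one fiber are not proportional.

Put $\varphi_{xx'}(y)=K(x,y)\overline{K(x',y)}$. A Wheatstone bridge with
middle edge $F$ realizes
\begin{equation}\label{eq:bridge}
 \widehat F(x,x')
  =\sum_{y,y'}F(y,y')\varphi_{xx'}(y)\overline{\varphi_{xx'}(y')}
  =\sum_{y,y'}F(y,y')\varphi_{yy'}(x)\overline{\varphi_{yy'}(x')}.
\end{equation}
This matrix has constant diagonal. By the first expression, it is
entrywise positive when $F$ is positive definite. By the second, if $F$
is nonnegative, then $\widehat F$ is positive semidefinite and its range
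is spanned by the $\varphi_{yy'}$ with $F(y,y')\ne0$.

Write $x\approx x'$ if $\varphi_{xx'}$ depends only on $s$. We call the
equivalence classes of this relation simply \emph{classes}.

\begin{lemma}\label{lem:classes}
Every available nonnegative positive definite matrix vanishes between
different classes. Rows of $K$ from different classes are orthogonal on
every fiber. The indicator $Q$ of $\approx$ is available.
\end{lemma}
\begin{proof}
For such a matrix $F$, we have $\widehat F\in\mathcal P_X$. Its range
therefore consists of functions of $s$, which proves the first claim.

Put $g_t=\sum_{y\in X_t}\varphi_{xx'}(y)$. Then
$\widehat E(x,x')=\sum_{t,t'}E(t,t')g_t\bar g_{t'}$. This is nonnegative,
and it vanishes exactly when all $g_t$ do. The off-diagonal entries of
$\widehat E\circ E$ are strictly smaller than its constant diagonal.
Indeed, between fibers $E<1$, and within a fiber $\varphi_{xx'}$ is not
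constant. A high entrywise power is thus positive definite. By the first
claim, $g\ne0$ implies $x\approx x'$. The converse is clear, so $Q$ is
the support of $\widehat E$.
\end{proof}

For $b:X\to\{\pm1\}$, multiplying $C(x,y)$ by $b(x)b(y)$ and every odd
unary by $b$ changes no closed value. We call this a \emph{sign change}.

\begin{lemma}\label{lem:product}
Every class meets every fiber exactly once, so that
$X=X_0\times\{\pm1\}^d$. After a sign change,
$K=H\otimes\bigotimes_rW(\zeta_r)$. Here $H$ is a symmetric Hadamard
matrix with unit diagonal, and its entries and the $\zeta_r$ are roots of
unity.
\end{lemma}
\begin{proof}
\emph{A class that misses a fiber gives a crossing.}
The matrix $\delta Q\delta$ is multiplicative by Lemma~\ref{lem:bits}.
Its support $\gamma$ is therefore the relation of agreeing on some set
$R$ of bits. Suppose that $R\ne\varnothing$. Up to a scalar,
$E_R=E\gamma$ is the part of $E$ on the bits in $R$. The largest entries
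of $E\circ E_R^{\circ-1}$ give the relation $\delta'$ of agreeing outside
$R$.

Let $K_{st}$ be the block of $K$ on $X_s\times X_t$. Take a four-cycle
with edges alternately $K$ and $\overline K$, and attach a terminal to
each corner by $\delta$. Its signature depends only on the fibers of the
terminals, and equals
\[
 \Phi(s,t,s',t')=\Tr(K_{st}K_{s't}^*K_{s't'}K_{st'}^*).
\]
Impose $\delta'$ along all edges. No class meets two distinct fibers that
agree outside $R$. By Lemma~\ref{lem:classes} and the symmetry of $K$, we
get $\Phi=0$ unless $s=s'$ and $t=t'$. In that case
$\Phi=|X_t|^2\sum_c|c\cap X_s|^2$, summed over the classes. This is
independent of $t$, and by symmetry also of $s$.

Thus $\Phi$ is a crossover for the bits in $R$. The other bits are
constant on each component and contribute a known factor. We can then
evaluate $E_R$ on arbitrary graphs, contrary to
Theorem~\ref{thm:ends}(1). Hence $R=\varnothing$. The bipartite support
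of $Q\delta$ is now connected, and so it is complete. Every class meets
every fiber.

\emph{Factorization.}
Let $x\approx x'$ lie in one fiber. For $y\approx y'$ we have
$\varphi_{yy'}(x)=\varphi_{yy'}(x')$, which says that
$\varphi_{xx'}(y)=\varphi_{xx'}(y')$. So $\varphi_{xx'}$ is constant on
classes as well as on fibers. It is therefore constant, and $x=x'$.

Fix a fiber $o$ and put $H=K_{oo}$. This is Hadamard by
Lemma~\ref{lem:classes}. The cross ratio
\[
 \omega(s,t)=\frac{K(cs,c't)\,K(co,c'o)}{K(cs,c'o)\,K(co,c't)}
\]
does not depend on $c'$, because $cs\approx co$. By symmetry it does not
depend on $c$. Thus $K$ is a diagonal rescaling of $H\otimes\omega$. Once
$\omega$ is normalized to have unit diagonal, the rescaling is a sign
change.

The matrix $(K\circ\delta)^*(K\circ E)$ is a multiple of
$I\otimes(\omega\circ E)$, so Lemma~\ref{lem:phase} applies to $\omega$.
If a square of the cube has edge values $a,b,c,e$ in cyclic order, then
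$ab=ec$ and $ae=bc$. Hence $a/c=b/e=\pm1$. All edges in direction $r$
thus have value $\pm\zeta_r$, and the signs multiply to one around every
square. A further sign change removes them.
\end{proof}

\begin{lemma}\label{lem:unaries}
Every available unary has the form $f(c,s)=f_0(c)\prod_{r\in J}s_r$ for
some set $J$.
\end{lemma}
\begin{proof}
On each class, $(I\otimes E)|f|^2$ is zero or positive. It is constant
there by Theorem~\ref{thm:LM}(3). Hence every available unary has
constant modulus on each class.

On the wire of $f$ we have $D=I\otimes\bigotimes_rW(z_r)$. Here
$z_r=\chi(\rho_r)$ if $f$ is even, and $z_r=\zeta_r\chi(\rho_r)$ if $f$
is odd. Fix a class on which $f\ne0$, and take $\chi(\rho)=\rho^h$. The
limit used in Lemma~\ref{lem:phase}, applied to $D\diag(f)D$, shows that
$|\sum_{z\in[x,y]}f(z)|$ is multiplicative.

Normalize the values of $f$ on a square to $1,a,b,e$, with $e$ opposite
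to $1$. Multiplicativity gives
\[
 |1+a|=|b+e|,\qquad |1+b|=|a+e|,\qquad |1+a+b+e|=|1+a|\,|1+b|.
\]
If $e\ne ab$, the first two equations force $e=\bar ab=a\bar b$ with $a$
nonreal. Then $(b,e)=\pm(a,1)$, and the third equation fails. So $f$ is a
multiple of a product $\bigotimes_r(1,a_r)$ on the class. The unary $Df$
also has constant modulus, so $|1+za_r|=|z+a_r|$ for a dense set of
complex $z$. Hence $a_r=\pm1$.

Suppose that two classes $c,c'$ carry different sign patterns. In
$D(ff^{\mathsf T}\circ\delta)D$, the block $(c,c)$ is nowhere zero. The
block $(c,c')$ is nonzero but has zero entries, because
$W(z)\diag(1,-1)W(z)$ is diagonal. The modulus of this matrix contradicts
Theorem~\ref{thm:LM}(1).
\end{proof}

\subsection{The Hadamard core}

A \emph{core} is a spin system that is not hard and has $d=0$. Its matrix
is a Hadamard matrix $H$ of roots of unity, and its classes are
singletons. Write $n=|X|$.

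\begin{lemma}[Rigidity]\label{lem:rigid}
The following hold in a core.
\begin{enumerate}
\item The nonzero values of an available unary have ratios that are roots
of unity.
\item Every available positive symmetric matrix is constant. Every
available nonnegative positive definite matrix is diagonal.
\item Only finitely many available orthogonal projections on $A$ have
entries in a given number field.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $u=|f|^2$, $G=H\diag(u)H^*$, and $F=G\circ\overline G$. Inverting the
formula for $G$ shows that $u$ lies in the range of $\widehat F$. Also
$F=\sum_{z,z'}u(z)u(z')\varphi_{zz'}\varphi_{zz'}^*$. By
\eqref{eq:bridge}, $\widehat F(y,y')\ge n^2u(y)u(y')$. So the support of
$u$ lies in one component of $\widehat F$. There $\widehat F$ is a
multiple of a proper Ising matrix, and $u$ is a function of its bits.
Theorem~\ref{thm:LM}(3) makes $\widehat Fu$, and hence $u$, constant on
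this component. Thus every available unary has constant modulus on its
support. Applying this to $\chi(f^2)$ for all $\chi$ proves part 1.

Part 2 follows from part 1, $d=0$, and Lemma~\ref{lem:classes}.

Let $P$ be an available orthogonal projection. By part 1, each nonzero
block of $|P|$ is a multiple of a proper Ising matrix. By
Lemma~\ref{lem:phase}, the Hermitian phases of $P$ multiply to one around
every square. The block of $P$ is then diagonally conjugate to the block
of $|P|$. A proper Ising matrix with at least one bit has two distinct
nonzero eigenvalues, so there are no bits. Each block thus has entries
proportional to $v(x)/v(y)$, with $|v|=1$. For positive $\chi$, the row
sums of $\chi(P)$ are constant on the block by part 1. Hence all
$v(x)/v(y)$ are roots of unity, which proves part 3.
\end{proof}

\begin{proposition}\label{prop:core}
A spin system that is not hard reduces to a core with finitely many
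unaries, and this core reduces to a finite part of the system. Up to a
sign change, $C$ is the tensor product of the core matrix and a complex
Ising matrix.
\end{proposition}
\begin{proof}
We use induction on $|X|$. If $d=0$, Lemma~\ref{lem:rigid} leaves
finitely many unaries up to scalars. If $d>0$, form the smaller system
with matrix $H$ and the unaries $f_0$ of Lemma~\ref{lem:unaries}. Every
closed value is the product of a value of this system and $d$ Ising
values, which the FKT algorithm computes.

Conversely, lift a connected network of the smaller system by using
$K\circ\delta=H\otimes I$ and the unaries $f$. If the product of their
sign patterns is trivial, its value is multiplied by $2^d$. For each
nontrivial pattern, fix one connected network with that pattern and
nonzero value in the smaller system. Join its lift to ours by an edge
$\delta$, and divide by the known factor. If no such network exists, the
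value is zero. So the smaller system is not hard, and induction applies.
\end{proof}

\section{From a Hadamard core to unrestricted graphs}\label{sec:cross}

Fix a core with finitely many unaries. Let $e\in A$ be the normalized
all-ones vector.

\subsection{Cylinders and the braid relation}

\begin{lemma}[Cylinder lemma]\label{lem:cyl}
Let $B$ be a tensor power of $A$, and let $P$ be an available orthogonal
projection on $B\otimes R$. If its range contains $B\otimes v$ for some
$v\ne0$, then $P=I\otimes P'$. The mirror statement also holds.
\end{lemma}
\begin{proof}
By induction we may take $B=A$. Let $P_{xy}$ be the blocks of $P$. Put
$\Theta=n^{-1}\sum_xP_{xx}$, and let $q\ne0$ project onto its fixed
space. Then $0\preceq\Theta\preceq I$ and $P_{xy}q=[x=y]\,q$. All blocks
are supported on the support of $\Theta$.

Two copies of $P$ realize the symmetric nonnegative matrix
$\Tr(\Theta^jP_{xy}\Theta^jP_{yx})$. As $j\to\infty$, it tends to
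$(\Tr q)I$. For large $j$ it is positive definite, and so it is diagonal
by Lemma~\ref{lem:rigid}. Hence $P_{xy}=0$ for $x\ne y$.

Likewise, $\Tr(\Theta P_{xx}\Theta P_{yy})$ is available and symmetric,
and its entries are at least $\Tr q$. It is therefore constant. It is the
Gram matrix of the operators $\Theta^{1/2}P_{xx}\Theta^{1/2}$, so all
$P_{xx}$ are equal.
\end{proof}

Define a box with four $A$-legs, in cyclic order, by
\[
 \sigma(a,b,c,d)=n^{-1}H(a,b)\,\overline{H(b,c)}\,H(c,d)\,\overline{H(d,a)}.
\]
As a map from $(a,b)$ to $(d,c)$, it is a product of three unitaries. Its
rotation by one leg is $\bar\sigma=\sigma^{-1}$. Orthogonality of the
rows of $H$ gives
\begin{equation}\label{eq:unit}
 \sigma(e\otimes a)=a\otimes e,\qquad \sigma(a\otimes e)=e\otimes a.
\end{equation}

For a tensor power $R$ of $A$, let $L^\pm:A\otimes R\to R\otimes A$ move
the first wire across the others using $\sigma^{\pm1}$. A box $F\in R$ is
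\emph{invariant} if $L^\pm(a\otimes F)=F\otimes a$ for all $a$ and both
signs. The vector $e$ is invariant, and so are cups, by the rotation
property. Thus a map is invariant exactly when it commutes with both
ladders $L^\pm$. Invariance is preserved by gadgets, adjoints, and
functions of self-adjoint operators.

\begin{lemma}\label{lem:braid}
The box $\sigma$ and all spiders on $A$ are invariant.
\end{lemma}
\begin{proof}
Let $u=(\sigma_2\sigma_1\sigma_2)^{-1}\sigma_1\sigma_2\sigma_1$ act on
$A^{\otimes3}$. By \eqref{eq:unit}, $u$ is the identity whenever one of
its inputs is $e$. Add a fourth wire, and let $P$ project onto the cup on
wires $3,4$. The range of $uPu^*$ contains
$A\otimes e\otimes\mathrm{cup}$, so Lemma~\ref{lem:cyl} applies.
Evaluating with $e$ on the first wire gives $uPu^*=P$. Hence $u$ acts as
the identity on wire $3$. Putting $e$ on that wire gives $u=I$. This
braid relation makes $\sigma$ invariant.

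Next let $P$ be the equality projection on $A\otimes A$. Its range
contains the cup. Thus $L^\pm(I\otimes P)(L^\pm)^*=P'\otimes I$, and
\eqref{eq:unit} gives $P'=P$. All spiders on $A$ are built from $P$ and
$e$.
\end{proof}

\subsection{A finite reference frame}

The remaining boxes need not be invariant. Call an available box
\emph{anchored} if it has nonzero inner product with an available
invariant box.

\begin{lemma}\label{lem:anchor}
Up to a known scalar, every core network can be rewritten in polynomial
time with only $A$-wires and boxes from a fixed finite set, so that all
but one of its boxes are anchored.
\end{lemma}
\begin{proof}
\emph{Pairs of odd wires.}
Let $p_x$ be the coordinate projections on $V$, and let $q_y$ project
onto the columns of $H$. The gadget $x\otimes y\mapsto\sqrt n\,p_xq_y$ is
a unitary from $A\otimes A$ to $\End(V)=V\otimes V$. The change of basis
from $q_yp_x$ to $p_xq_y$ is $\bar\sigma$. So matrix multiplication
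becomes a crossing followed by two spiders. The trace and the restriction
to the diagonal are built from $e$ and wires.

These operations are therefore invariant. After grouping consecutive
$V$-legs in pairs, the same holds for every spider on $V$ and every
noncrossing pairing of $V$-legs.

\emph{Moving the unaries.}
Merge spiders joined by $A$-wires, and place each even unary as
$\diag(f)$ on a small $V$-loop. Now only $V$-wires remain. Choose an even
$\nu$ such that, after scaling, all nonzero unary values are $\nu$th
roots of unity.

Move the unary boxes to the outer face, sorted by type, along arcs with
polynomially many crossings. Where the arc of $f$ crosses a wire, insert
the disconnected box $f^*\otimes I_V\otimes f$. It absorbs $f$ on one
side and recreates it on the other, and multiplies the value by
$\|f\|^2$. In the outer face, group equal unaries into boxes
$f^{\otimes\nu}$. The boundedly many left over form the exceptional box.

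Every box now has an even number of legs, so the faces can be colored
black and white. Pair the two legs at each white corner, and replace the
boundary of each white face by the trace of a product. Split large
spiders and products into bounded ones.

It remains to find anchors. For $H$, use the identity, since $\Tr H=n$.
For $f^{\otimes\nu}$, use the spider, since $\sum_xf(x)^\nu>0$. For
$f^*\otimes I_V\otimes f$, a noncrossing pairing joins $f^*$ to $f$
through $I_V$ and gives $\|f\|^2$.
\end{proof}

Let $C=A\otimes A$, and let $L:C\otimes R\to R\otimes C$ move one of its
wires by $L^+$ and the other by $L^-$. The \emph{orbit} $O(F)$ of $F\in R$
is the smallest subspace such that
$L(C\otimes F)\subseteq O(F)\otimes C$. It contains $F$. Its projection
is available when $F$ is, and
\begin{equation}\label{eq:orbit}
 \dim O(F)\le(\dim C)^2=n^4,
\end{equation}
however many legs $F$ has. Write $F\preceq F'$ if an available invariant
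map sends $F'$ to $F$. Such a map sends $O(F')$ onto $O(F)$.

\begin{lemma}[The marker]\label{lem:marker}
For available $F$, the projection onto $O(F)$ is invariant. There is an
anchored vector $m$ such that, for every anchored $F$,
\[
 m\otimes F\preceq m,\qquad F\otimes m\preceq m,\qquad
 \sum_{x\in X}x\otimes m\otimes x\preceq m.
\]
\end{lemma}
\begin{proof}
Move two copies of $C$ across $F$. This is an isometry from $C\otimes C$
to $R\otimes C\otimes C$. The vectors sent into
$O(F)\otimes C\otimes C$ form the top eigenspace of an available
operator. This space contains $C\otimes e^{\otimes2}$ and
$e^{\otimes2}\otimes C$. By Lemma~\ref{lem:cyl}, it is all of
$C\otimes C$. Hence $L(C\otimes O(F))=O(F)\otimes C$, which proves the
first claim.

By \eqref{eq:orbit}, we can choose an anchored $m$ whose orbit has
maximum dimension. Let $F'$ be any of the three displayed vectors. It is
anchored. Contracting $F$ with its anchor, or the two outer legs with
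$e$, gives $m\preceq F'$. By maximality, the resulting surjection
$O(F')\to O(m)$ is a bijection. Its inverse is available and invariant,
and sends $m$ to $F'$.
\end{proof}

Use $U=O(m)$ as a wire. Call an available invariant box \emph{marked} if
it has one input and one output $U$-leg, its other legs are $A$-legs, and
it sends $m$ to $m\otimes r$ for some $r$. The legs of $r$ may lie on
both sides of $m$. By Lemma~\ref{lem:marker}, marked boxes can emit any
anchored box, and can carry $m$ across an $A$-wire without changing
either.

\begin{lemma}\label{lem:marked}
A nonzero marked box has positive definite marginals on both $U$-legs.
\end{lemma}
\begin{proof}
The support of the output marginal is invariant and contains $m$, so it
is $U$. For the input we must show that the box is injective on $U$.
Carrying $m$ across some legs, we may assume that $r$ lies on its right.

We have $r\preceq m$, and hence $r^*\preceq m^*$. The vector $m^*$ is
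anchored, so $m\otimes r^*\preceq m\otimes m^*\preceq m$. Contracting
$r^*$ with $r$ gives
$m\preceq m\otimes r^*\otimes r\preceq m\otimes r$. Thus
$\dim O(m\otimes r)\ge\dim U$. The box maps $U$ onto $O(m\otimes r)$, so
it is injective.
\end{proof}

\begin{proposition}\label{prop:invariant}
The core reduces to connected planar networks over a finite set of
available invariant tight boxes, each with at least two legs.
\end{proposition}
\begin{proof}
Start from Lemma~\ref{lem:anchor}, with exceptional box $F_0$. Draw a
simple closed curve that touches every box and crosses polynomially many
wires, and cut it at $F_0$. Send $m$ along the curve. Use marked boxes to
cross the wires and to emit all boxes other than $F_0$. The result is one
large marked gadget $\Psi$ with $\Psi m=m\otimes r$. The desired value is
the contraction of $r$ with $F_0$.

This value is a linear functional of $\Psi$. For each of the finitely
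many $F_0$, fix marked boxes $\Psi_i$ that span all marked boxes of this
shape. On their span, the functional is a fixed linear combination of the
inner products $\langle\Psi_i,\Psi\rangle$. These are connected closed
networks of marked boxes and their adjoints.

To make the boxes tight, put the projection $p=I$ on every $A$-wire, and
compress each box by the projections on its legs. Whenever a marginal has
smaller support than $p$, replace $p$ by the projection onto that
support. This preserves the value. It happens at most $n$ times on each
wire. All these projections are available, invariant, and defined over
one number field. By Lemma~\ref{lem:rigid}(3), only finitely many occur.
If a box becomes zero, so does the value. Otherwise its $U$-legs have
positive definite marginals by Lemma~\ref{lem:marked}.
\end{proof}

\subsection{Face loops make the crossing symmetric}

From now on, all wires are ranges of available invariant projections.
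Call $b\in B$ \emph{transparent} if $L^+(a\otimes b)=L^-(a\otimes b)$ for
all $a\in A$. Let $\Pi_B$ project onto the transparent vectors.

\begin{lemma}\label{lem:transparent}\leavevmode
\begin{enumerate}
\item $\Pi_B$ is available and invariant, and commutes with invariant
maps.
\item If an invariant box is fixed by $\Pi$ on all legs but one, then it
is also fixed by $\Pi$ on that leg.
\item The partial trace $\Lambda_B=\Tr_A\Pi_{B\otimes A}$ is positive
definite, and so is its mirror version.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\omega=n^{-1}\Tr_A((L^-)^{-1}L^+)$. Compute the trace in an
orthonormal basis containing $e$. Then $\omega$ is an average of
contractions, one of which is $I$. So $\|\omega b\|=\|b\|$ exactly when
$b$ is transparent. Thus $\Pi_B$ projects onto the fixed space of
$\omega^*\omega$, which gives part 1.

For part 2, both ladders pass the whole box with the same result. They
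agree on the other legs, so they agree on the support of the last leg.

For part 3, it suffices to take $B=A^{\otimes k}$, and we use induction
on $k$. The case $k=0$ holds because $e$ is transparent. A cup around
$e^{\otimes(k-1)}$ is transparent, so the support of $\Lambda_B$ contains
$A\otimes e^{\otimes(k-1)}$. By induction it also contains
$e\otimes A^{\otimes(k-1)}$. By Lemma~\ref{lem:cyl}, it is all of $B$.
\end{proof}

\begin{proposition}\label{prop:transparent}
The core reduces to planar networks over a finite set of available
invariant tight boxes whose wires are transparent.
\end{proposition}
\begin{proof}
Take a network from Proposition~\ref{prop:invariant}. Run an $A$-loop
along the boundary of every face, which multiplies the value by $n$ per
face. An edge $B$ becomes a bundle $A\otimes B\otimes A$. Choose a
spanning tree. The other edges form a spanning tree of the dual graph,
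which we root at the outer face.

On each edge of the dual tree, insert $\Pi$ on the bundle. Also insert
$n\Lambda^{-1}$ on the part formed by $B$ and the loop of the parent
face. Closing the loop of a leaf face gives $n\Lambda^{-1}\Lambda=nI$, as
it did before. Removing leaves one at a time shows that the value is
unchanged. Next insert $\Pi$ on the edges of the spanning tree, starting
at its leaves. Each of these insertions changes nothing, by
Lemma~\ref{lem:transparent}(2).

Every edge now carries the transparent wire
$D=\operatorname{im}\Pi_{A\otimes B\otimes A}$. The maps $\Lambda^{-1}$
commute with $\Pi$ and are invertible on $D$, so they are tight.

Consider an old box with $k\ge2$ legs, together with its $k$ corner arcs
and $k$ projections. To compute its marginal on leg $1$, omit the
redundant projection on leg $k$. The arc between legs $k-1$ and $k$ then
closes around the projection on leg $k-1$. This gives an operator
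$\Lambda\succeq\varepsilon I$. Repeat with legs $k-2,\ldots,2$. The
marginal is thus at least a positive multiple of
$\Pi(I\otimes\rho\otimes I)\Pi$, where $\rho$ is the old marginal. It is
positive definite on $D$.
\end{proof}

We use the Doplicher--Roberts theorem in its graded form
\cite{DR,Muger07}. Consider a $C^*$-tensor category with conjugates,
direct sums, subobjects, a simple unit, and a unitary symmetry. The
theorem gives a faithful symmetric tensor $*$-functor from it to the
finite-dimensional super Hilbert spaces.

\begin{proposition}\label{prop:holant}
The core is Turing equivalent to the fermionic Holant problem of a finite
language of tight even tensors.
\end{proposition}
\begin{proof}
Take the transparent wires as objects, and the linear spans of available
invariant boxes as morphisms. By Lemma~\ref{lem:braid}, the ladders
define a unitary braiding. On transparent wires it is a symmetry.
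Complete the category under direct sums and subobjects, and apply the
theorem.

The boxes of Proposition~\ref{prop:transparent} become tight even
tensors, and crossings become graded swaps. Cups remain cups, since a
$*$-functor preserves standard duality maps. Every closed diagram keeps
its value. This gives reductions in both directions.

Finally, we can take the new tensors to be algebraic. Prescribing all
closed values imposes polynomial equations, with real algebraic
coefficients, on the real and imaginary parts of their entries. Finitely
many of these equations imply the rest. Tightness adds finitely many
inequations. A real solution exists, so a real algebraic solution exists.
\end{proof}

\section{Tight fermionic networks}\label{sec:fermion}

\begin{proposition}\label{prop:fermion}
The fermionic Holant problem of a finite language of tight even tensors
is in $\FP$ or is $\shP$-hard.
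\end{proposition}

Assume that the problem is not hard. Gadgets may now use graded swaps. A
curl gives the parity operator $\theta$ on each wire.

A subspace of $\End(B)=B\otimes B^*$ is \emph{available} if its
orthogonal projection is. Subalgebras are unital, graded, and closed
under adjoints. We write $\gt$ for the graded tensor product. Across a
cut, it differs from the ordinary product by replacing each odd left
factor $a$ with $a\theta$. This replacement permutes the subalgebras and
preserves their even parts, and we suppress it.

\subsection{Classical labels}

A \emph{classical algebra} on $B$ is an available commutative algebra of
even operators. The ranges of its minimal projections are its
\emph{sectors}, and their indices are \emph{labels}. As a wire, this
algebra is purely even. Its multiplication gives equality tensors on
labels, once the dimension weights are removed by interpolation. So the
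available functions of labels are closed under the operations of a
counting CSP.

By Theorem~\ref{thm:ends}(1), every available nonnegative matrix on
tuples of labels has block rank one. We record three consequences.

\begin{enumerate}
\item[(L1)] The nonzero values of an available vector-valued function $v$
of labels are pairwise parallel or orthogonal. Indeed, block rank one of
$|\langle v(x),v(y)\rangle|^2$ gives equality in Cauchy--Schwarz at each
nonzero entry. Being parallel is the support relation of this matrix.

\item[(L2)] The supports of available functions of labels are closed
under conjunction and projection, and they are rectangular. Hence one
Mal'tsev operation preserves them all \cite{DRich}.

\item[(L3)] The projection onto a single sector can be simulated. Replace
the constants by one tuple $z$ of variables, shared by all their
occurrences. The resulting function of $z$ lies in the span of the gadget
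functions. On that span, evaluation at a point is a fixed combination of
inner products with gadget functions.
\end{enumerate}

From now on, the available boxes are also closed under (L3).

\begin{lemma}[Summing over labels]\label{lem:sum}
Let $B$ carry a classical algebra. Evaluation over a finite available
language reduces to evaluation over the boxes obtained by restricting
their $B$-legs to sectors.
\end{lemma}
\begin{proof}
We follow \cite{CC}. A relation preserved by the Mal'tsev operation has a
generating \emph{frame} of linear size \cite{BD,DRich}. In polynomial
time, one can project a frame to a prefix, add a preserved constraint of
bounded arity, and express a tuple in terms of the frame or reject it.

Suppose that we have a frame for the support $R$ of an available function
$v$ with values in a space of bounded dimension. Suppose also that we can
test whether two values are parallel. Call the line through $v(x)$ the
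\emph{type} of $x$. By (L1) and (L2), there are boundedly many types, and
they form a quotient algebra of $R$. Closing the types of the frame under
the Mal'tsev operation gives its table and a representative of each type.
Appending the types gives a frame for the graph of the type map. With no
further tests, we can then compute the type of any tuple, and a frame for
any preserved union of types.

Let $F(x)$ be the value of the network when its $k$ edges of kind $B$
have the labels $x$. The oracle evaluates $F$. To find a frame for its
support, first cut all edges. The labels for which the resulting tensor
is nonzero form the solution set of a CSP instance. Now rejoin the edges
one at a time. At each step, let $v(x)$ be the joint marginal on the two
legs to be joined. Inner products of these marginals are oracle values.
The new support is the union of the types that survive the contraction.

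Finally, put $F_k=F$ and $F_{t-1}(x)=\sum_aF_t(x,a)$. Apply the
construction to the rows $v(x)=F_t(x,\cdot)$. For each type, store a
label $a$ with nonzero entry, and the ratio of the row sum to that entry.
One evaluation of $F_{t-1}$ then costs one evaluation of $F_t$. The types
with nonzero ratio give a frame for its support. Thus $F_0$ is computed
in polynomial time.
\end{proof}

Split each wire of the language into sectors repeatedly, until no sector
has a nontrivial classical algebra. This takes a fixed number of
applications of Lemma~\ref{lem:sum}.

The resulting nonzero boxes are still tight. To see this, first restrict
one leg to a final sector, where the marginal $\rho$ is positive
definite. Splitting another leg writes $\rho=\sum_a\rho_a$. By (L1), the
operators $\rho^{-1/2}\rho_a\rho^{-1/2}$ are parallel or orthogonal, and
their sum is $I$. So they span a classical algebra, which must be
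trivial. Each $\rho_a$ is therefore a multiple of $\rho$, and we can
repeat the argument.

We may thus assume that no wire $B$ of the language has a nontrivial
classical algebra. Let $\cA\subseteq\End(B)$ be an available subalgebra,
with homogeneous orthonormal basis $a_i$. Its graded commutant is the
range of the gadget
$x\mapsto\sum_i(-1)^{|a_i||x|}a_ixa_i^*$. So its graded center is
classical, and hence trivial. By the structure theory of graded central
simple algebras \cite{Wall}, $\cA$ is a full matrix algebra on a super
space, or $M_k\otimes\Cl_1$. Here $\Cl_1$ is generated by one odd
involution. Moreover, $\End(B)$ is the graded product of $\cA$ and its
graded commutant.

Fix a factorization of each $\End(B)$ into minimal nontrivial available
subalgebras, which we call \emph{primes}. A box is then a pure state on
the graded product of the primes of its legs.

\subsection{Interactions and correlations}

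A \emph{family} is an algebraic map from an irreducible variety whose
values at algebraic points are available. Irreducible constructible sets
through the identity generate a closed connected group, in boundedly many
steps \cite[\S7.5]{Humphreys}. So each wire $B$ has a largest connected
algebraic group of operators whose algebraic points are all available.
This group contains the invertible members of every family that has $I$
in its closure.

Let $\mathfrak g(B)$ be its Lie algebra. These algebras are closed under
adjoints, partial traces, and conjugation by available invertible
operators. An \emph{interaction} is an element
$h=\sum_ia_i\gt b_i$ of $\mathfrak g(B\otimes B')$ whose two partial
traces vanish. Its \emph{left support} is the span of the $a_i$ in a
shortest such expression. Let $\mathfrak m(B)$ be the sum of all left
supports, over all $B'$.

\begin{lemma}\label{lem:interaction}
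The elements of $\mathfrak m(B)$ are odd, and their anticommutators are
scalars.
\end{lemma}
\begin{proof}
Conjugation by $\theta\otimes I$ separates the part of an interaction
that is even on each wire. Suppose this part is nonzero. Then the group
contains an algebraic positive definite $P$ that preserves both parities
and is not a tensor product.

Apply Theorem~\ref{thm:ends}(2) to the map $Y\mapsto PYP$ on two copies
of $\End(B\otimes B')$, written in a Hermitian orthonormal basis. Here
$P$ acts on $B$ in the first copy and on $B'$ in the second. It follows
that networks of copies of $P$ with ordinary crossings are hard. In such
a network, the wires form closed curves of constant parity. Two distinct
curves cross an even number of times, and the sign of a self-crossing is
cancelled by $\theta$. So these networks are fermionic networks, a
contradiction. All interactions are therefore odd on both sides.

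Now take interactions $\sum a_i\gt b_i$ on $B\otimes B'$ and
$\sum a'_j\gt b'_j$ on $B\otimes B''$. Their commutator is
$-\sum\{a_i,a'_j\}\gt b_i\gt b'_j$, which is even on $B$. By the first
part, every $\{a_i,a'_j\}$ is a scalar.
\end{proof}

Let $\rho$ be an available positive semidefinite operator on $B\otimes T$
with $\Tr_T\rho=I$. Put $\rho_a=\Tr_B((a\otimes I)\rho)$. Call a
projection $p$ on $B$ \emph{mirrored} if $\rho_p\rho_{I-p}=0$. In that
case $(p\otimes I)\rho=(I\otimes p')\rho$, where $p'$ projects onto the
support of $\rho_p$ and commutes with $\rho_I$.

\begin{lemma}\label{lem:correlation}
The mirrored projections span an available subalgebra $\cN$. If
$\cN=\mathbb CI$ and $\rho$ is not a product, there is a nonzero
interaction whose left support lies in the span of the left tensor
factors of $\rho$.
\end{lemma}
\begin{proof}
Define the available map $\Psi$ on $\End(B)$ by
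$\langle a,\Psi b\rangle=\Tr(\rho_I^{-1/2}\rho_a^*\rho_I^{-1/2}\rho_b)$.
It is positive semidefinite, unital, trace preserving, and completely
positive. Its fixed space is therefore an available subalgebra. A
projection $p$ is fixed exactly when $\langle I-p,\Psi p\rangle=0$, that
is, when it is mirrored.

In the stated case, $\Psi$ has a second largest eigenvalue
$\lambda\in(0,1)$. Let $a_i$ be an orthonormal basis of its eigenspace.
Rotate the box $\Psi^j$ to an operator on $B\otimes B^*$. It becomes
\[
 (\dim B)^{-1}I+\lambda^j\sum_ia_i\otimes\bar a_i+o(\lambda^j).
\]
Interpolation puts these operators in one family. The direction in which
they approach the identity is the required interaction.
\end{proof}

\subsection{Majorana primes and Weyl primes}

A prime $\cA$ is \emph{Majorana} if it contains the left support of a
nonzero interaction. Let $\mathfrak m(\cA)$ be the sum of the left
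supports that it contains. An even element $Y=\sum_JY_J\gamma_J$ of a
Clifford algebra, with $Y_\varnothing\ne0$, is \emph{Gaussian} if
$Y_J/Y_\varnothing=\operatorname{Pf}(Y_{ij}/Y_\varnothing)_{i,j\in J}$
for all $J$.

\begin{lemma}\label{lem:gauss}
A Majorana prime is the Clifford algebra of $\mathfrak m(\cA)$. Every
available element of nonzero trace in a product of Majorana primes is
Gaussian.
\end{lemma}
\begin{proof}
Let $h=\sum a_i\gt b_i$ be an interaction with left support in $\cA$.
Commute it with $h^*$ acting on a second copy of $B$ and the same $B'$.
This gives a multiple of $\sum\{b_i,b_j^*\}\,a_i\gt a_j^*$, whose
coefficient matrix is positive definite. Sum such elements and symmetrize
using the swap. We obtain an interaction
$\sum_ic_i\gamma_i\gt\gamma_i$, where $c_i>0$ and the $\gamma_i$ are
anticommuting Hermitian involutions spanning $\mathfrak m(\cA)$.

The Zariski closure of its exponentials is a torus that rotates each
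$\gamma_i$ into its copy. For a generic algebraic point of this torus,
the left tensor factors span the whole Clifford algebra. That algebra is
thus available, and equals $\cA$ by minimality.

Conjugate by a point of the torus near $I$, and trace out the first copy.
This multiplies $\gamma_J$ by $\prod_{i\in J}\varepsilon_i$, with all
$\varepsilon_i$ small and nonzero. Apply this map to every factor of $Y$.
The result $Y'$ is available and invertible, so it normalizes the space
$\mathfrak m$ of the combined wire. By Lemma~\ref{lem:interaction}, each
$Y'\gamma_iY'^{-1}$ has scalar anticommutators with all generators. It is
therefore linear in them. So $Y'$ belongs to the Clifford group and is
Gaussian. The Pfaffian identities are unchanged by rescaling the
$\gamma_i$, so $Y$ is Gaussian too.
\end{proof}

Fix a tight box and one of its primes $\cA$ that is not Majorana.
Normalize the marginal on $\cA$ to the identity, using its inverse square
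root. Let $T$ be a set of other primes of the box, and apply
Lemma~\ref{lem:correlation} to the marginal on $\cA$ and $T$. By
minimality, either this marginal is a product, or $\cN=\cA$. In the
second case we say that $T$ \emph{sees} $\cA$. If $T$ does not see $\cA$,
then the remaining primes do, by uniqueness of purifications.

A \emph{Weyl basis} of $\cA$ is an orthogonal basis of unitaries whose
lines form a group and are the sectors of a classical algebra on the wire
$\cA$. It is \emph{abelian} if this group is abelian.

\begin{lemma}\label{lem:weyl}
If no single prime sees $\cA$, then $\cA$ has a Weyl basis.
\end{lemma}
\begin{proof}
Split a minimal set that sees $\cA$ into nonempty parts $T_1,T_2$, with
algebras $\cT_1,\cT_2$. Let $\rho$ be the marginal on $\cA$ and both
parts. Consider the available map
\[
 S:\cA\to\cT_1\gt\cT_2,\qquad a\mapsto\rho_a.
\]
Mirroring gives $\rho_a=\pi(a)\rho_I$, where $\pi$ is an
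antihomomorphism whose image commutes with $\rho_I$. The even trace on
$\cA$ is unique up to scale, so $S$ is a multiple of an isometry. Neither
part sees $\cA$. Hence $S$ followed by the trace on either $\cT_i$ has
rank one, and depends only on $\Tr a$.

Now regard $S$ as a box on the three wires $\cA,\cT_1,\cT_2$. Apply
Lemma~\ref{lem:correlation} to its marginal on the first two. We obtain
$\cN\subseteq\End(\cA)$, such that each $y\in\cN$ satisfies
$Sy=(y'\otimes I)S$ for some $y'$. Taking the trace on $\cT_2$ shows that
$\cN$ preserves the traceless elements. It therefore preserves the line
$\mathbb CI$. The even center of $\cN$ is a classical algebra, with
sectors $E_a$. One sector $E_0$ contains $I$, and $\cN$ acts on it by
scalars.

We claim that $\mathfrak m(E_0)=0$. Otherwise it contains an invertible
operator, so some interaction $\sum\gamma_i\gt b_i$ on $E_0\otimes B'$
has $\gamma_i(I)\ne0$. Apply the group of $E_0\otimes B'$ to the vector
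$I\in E_0$. This gives a family in $\cA\gt\End(B')$ through the identity,
with tangent $\sum\gamma_i(I)\gt b_i$. Then $\cA$ would be Majorana.

By Lemma~\ref{lem:correlation}, the restriction of $S$ to $E_0$ has a
product marginal on $E_0$ and $\cT_1$. Following it by the trace on
$\cT_1$ therefore gives a multiple of an isometry. This map has rank one,
so $E_0=\mathbb CI$.

Consider the matrix whose entry in row $(a,b)$ and column $c$ is the
squared norm of the component $E_a\otimes E_b\to E_c$ of multiplication.
It has block rank one, and row $(0,c)$ is supported only at $c$. So each
product $E_aE_b$ lies in one sector. The same argument applies to
$E_a^*E_b$. Since $\Tr(x^*x)>0$ for $x\ne0$, we get
$E_a^*E_a=\mathbb CI$. Thus each sector is spanned by a unitary, and the
sectors form a group.
\end{proof}

Call a prime that is not Majorana a \emph{Pauli prime} if it has an
abelian Weyl basis, and a \emph{strand} otherwise. Fix one Weyl basis for
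each prime that has one, choosing it abelian when possible.

\begin{lemma}[Factorization]\label{lem:factor}
Every tight box is a product of pure states on pairs of strands, a pure
stabilizer state on its Pauli primes, and a pure Gaussian state on its
Majorana primes.
\end{lemma}
\begin{proof}
Suppose that a single prime $\cA'$ sees $\cA$. Mirroring is an available
anti-isomorphism from $\cA$ onto a subalgebra of $\cA'$, and hence onto
$\cA'$. The state on $\cA\gt\cA'$ is then pure and splits off. This map
transports Weyl bases and interactions, so the two primes are of the same
kind. Remove all such pairs of strands. By Lemma~\ref{lem:weyl}, every
remaining prime that is not Majorana has a Weyl basis.

Let $g$ range over the products of elements of these bases, and let
$c(g)$ be its expectation in the normalized state. The symmetric matrix
$|c(g^{-1}h)|^2$ is available and has unit diagonal. Block rank one gives
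$|c(g)|\in\{0,1\}$. The lines with $|c(g)|=1$ form a group $G$, which
stabilizes the box up to phases.

Insert $g$ into the density matrix of the box and trace out these primes.
Call the resulting element of the Majorana primes $v_g$. For $g\in G$, it
is a phase times $v_I$. For $g\notin G$, it is traceless. The element
\[
 Y=\sum_gv_g\gt v_g^*\gt v_g\gt v_g^*
\]
is available. It agrees with $|G|\,v_I^{\otimes4}$ in degrees at most
two. Both are Gaussian by Lemma~\ref{lem:gauss}, so they are equal. Thus
the terms with $g\notin G$ sum to zero, separately for each parity. After
reordering, and up to a common sign, these terms are the positive
operators $(v_g\otimes v_g)(v_g\otimes v_g)^*$, with $v_g$ read as a
vector. Hence they all vanish. The state is therefore the product of a
stabilizer state and the Gaussian state $v_I$, and both are pure.

It remains to show that no strand is left. Suppose $\cA$ is one, and let
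$T$ be a minimal set that sees it. Choose $j\in T$. The set
$T\setminus\{j\}$ does not see $\cA$, so its complement $T'$ among the
other primes does. Any two Weyl elements of $\cA$ extend to members of
$G$, one by factors on $T$ and the other by factors on $T'$. Their
commutator is supported on $\cA$ and $j$. The prime $j$ does not see
$\cA$, and tightness makes every nontrivial Weyl element of $\cA$ have
expectation zero. So the commutator is trivial on $\cA$. The basis is
abelian, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fermion}]
After Lemma~\ref{lem:sum}, it remains to evaluate networks of the boxes
described in Lemma~\ref{lem:factor}. Their factorizations are fixed
algebraic data.

First we pass from algebras to spaces. For a strand $M_k\otimes\Cl_1$,
move the factor $\Cl_1$ to the Majorana part. Its pair state there is
Gaussian. On some wires, the Pauli and Majorana parts may then both have
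a factor $\Cl_1$ left over. Add an auxiliary wire $\mathbb C^{1|1}$ to
each of these, and give one of its two odd generators to each part. Every
box has an even number of such legs, because its Pauli state is pure.
Join their auxiliary wires in pairs. These wires form loops, each of
value $2$ after inserting $\theta$ where needed.

Each wire is now a product of super spaces, and each box is a product of
homogeneous vectors. Up to a computable reordering sign, the value is the
product of three values.

The strands form closed curves, which give supertraces of matrix
products. The Majorana part is a network of pure Gaussian vectors. These
and the graded swap are matchgate signatures, so a Pfaffian evaluates it
\cite{Valiant,Bravyi}.

In the Pauli part, an abelian Weyl basis of a full matrix algebra is the
Pauli basis of a finite abelian group, in suitable coordinates. Parity
acts on this basis by a character, so $\theta$ is a Pauli operator up to
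a phase. The graded swap is therefore a Clifford operator. Every tensor
in this part is thus a quadratic phase on a coset \cite{BV}. Their
contraction is a Gauss sum, which is computable in polynomial time
\cite[Lemma~2.8]{Zhou}.
\end{proof}

\section{The dichotomy}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Suppose the problem is not hard. Lemma~\ref{lem:system} and
Proposition~\ref{prop:core} give the form of $M$ and a Turing equivalent
core. Proposition~\ref{prop:holant} gives the fermionic problem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For connected nonbipartite support, the language of
Proposition~\ref{prop:holant} is tight. The claim therefore follows from
Proposition~\ref{prop:fermion}. A zero singleton contributes only on
isolated vertices.

In general, the value on a connected input is the sum of the values of
the support components. So the problem is in $\FP$ if every component is.
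Conversely, every component reduces to the whole problem by restricting
one root vertex, as in \cite[Lemma~2.3]{LM}. For complex weights, use the
span of the rooted signatures over $M$ and the available matrix
$\overline M$. This span is closed under conjugation. The weighted sum
over one component is a linear functional on it. It is therefore a fixed
combination of values obtained by attaching fixed rooted graphs at the
root. Hence one hard component makes $\PlGH{M,w}$ hard.
\end{proof}

The nonbipartite hypothesis is what identifies the row states of $H$ with
its column states. For a bipartite component, the four-cycle crosses a
row wire only with a column wire. Extending the dichotomy to that case
requires a further argument.

\end{document}
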